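# On diagonal forms over henselian local domains

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be a field and $d\geq 1$ an integer. One says that $K$ is $C_i$ if every form over $K$ of any degree $e\geq1$ in more than $e^i$ variables is *isotropic*, that is, has a nontrivial zero. Restricting to diagonal forms leads to the following invariant.

**Definition 1.1** (cf. [Pu]). We write $u_d(K)$ for the supremum of the integers $m$ such that there is an anisotropic form $a_1X_1^d+\dots+a_mX_m^d$ over $K$.

For $d=2$ and $K$ nonreal of characteristic different from $2$, this is the usual $u$-invariant. We prove that in dimension three, fraction fields of henselian domains satisfy the same bound as function fields.

**Theorem 1.2.** *Let $A$ be an excellent henselian local domain of dimension $3$ containing a field. Let $k$ be its residue field, $K$ its fraction field, and $d$ an integer invertible in $k$. If $k$ is $C_i$, then*
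$$u_d(K)\leq d^{\,i+3}.$$
*Equality holds if $k$ is finitely generated of transcendence degree $i$ over an algebraically closed field.*

In particular $u_d\big(k((x,y,z))\big)=d^3$ for $k$ algebraically closed of characteristic not dividing $d$. The ring $A$ may be singular and $k$ may be imperfect.

In dimension one the corresponding bound holds for all forms, by Greenberg [Gr]. In dimension two, Choi, Dai, Lam and Reznick [CDLR] treated diagonal forms over $\mathbf C((x,y))$ by Weierstrass preparation, and raised the question of the $u$-invariant in more variables. Quadratic forms over finite separable extensions of $k((x,y))$ are treated by Harbater, Hartmann and Krashen [HHK, 4.3]. See also Hu [Hu], who formulates a conjecture in every dimension. I know of no published upper bound in dimension three.

The theorem concerns diagonal forms only: I do not prove that $K$ is $C_{i+3}$. In dimension $n\geq4$ I obtain a reduction to $n-2$ variables (5.1), and the bound $d^{i+n}$ under a transversality hypothesis (6.1).

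The proof rests on the following algebraization theorem.

**Theorem 1.3.** *Let $A$ be a normal complete noetherian local domain of dimension $n\geq2$ containing a field, with residue field $k$. If $k$ has characteristic $p>0$, assume $[k:k^p]<\infty$. Let $\mathfrak p_1,\dots,\mathfrak p_r$ be primes of height one. There are subrings $S\subset A_0\subset A$ such that:*

1. *$S\simeq k[[t_1,\dots,t_{n-2}]]$, and $S$ contains a coefficient field of $A$;*
2. *$A_0$ is the henselization at a closed point of an $S$-algebra of finite type, and has transcendence degree $2$ over $S$;*
3. *$A$ is the completion of $A_0$, and $\mathfrak p_j=(\mathfrak p_j\cap A_0)A$ for every $j$.*

Algebraization as a relative *curve* is due to Gabber; we use the version of Gabber and Orgogozo [GO, §4]. The case $n=2$ goes back to Artin's algebraization of isolated singularities [Ar]. For regular $A$ over $\mathbf C$, Theorem 1.3 is the formal counterpart of a theorem of Levinson and Whitney (see [Wh]): a reduced analytic function can be made polynomial in two of the variables. That special case suffices for $\mathbf C((x,y,z))$. The additional work below deals with singularities, wild ramification and imperfect residue fields. Whitney's family of four lines with transcendental cross-ratio shows that $S$ cannot be replaced by $k$ when $n=3$.

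The method is to algebraize twice. We first present $A$ by a relative curve, choosing the parameters so that its generic fibre is smooth and the divisor is generically étale. These properties fail only over a hypersurface of the base. Elkik's theorems then algebraize the curve and the divisor separately along this hypersurface, and Newton's method makes the two algebraizations compatible.

After some recollections (§2), we give the lower bound (§3). Theorem 1.3 is proved in §4 and the upper bound in §5. The variant in arbitrary dimension is in §6. The choice of parameters is deferred to an appendix (§7).

## 2. Diagonal forms: recollections and complements

### 2.1. The fields $C_i$

**Theorem 2.1.1** (Lang [La], Nagata [Na], Greenberg [Gr]). *Let $k$ be a $C_i$ field. Every extension of $k$ of transcendence degree $j$ is $C_{i+j}$, and $k((t))$ is $C_{i+1}$.*

A $C_i$ field $k$ of characteristic $p>0$ satisfies $[k:k^p]\leq p^i$. Indeed, $\sum b_\nu X_\nu^p$ is anisotropic when the $b_\nu$ are linearly independent over $k^p$.

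### 2.2. Passage to the completion

**Lemma 2.2.1.** *Let $A$ be an excellent henselian local domain. Then $\widehat A$ is a domain, and $u_d(\operatorname{Frac}A)\leq u_d(\operatorname{Frac}\widehat A)$.*

*Proof.* The first assertion is [EGA IV, 18.9.2]. By Popescu's theorem [Po], solutions in $\widehat A$ of polynomial equations over $A$ can be approximated to any order by solutions in $A$. A sufficiently close approximation to a nonzero solution is nonzero. ∎

### 2.3. Elkik's theorems

Let $R$ be a complete noetherian local ring. We write $R\{y\}$ for the henselization of $R[y]$ at $(\mathfrak m_R,y)$. A polynomial $G\in R[y]$ is *distinguished* if it is monic of positive degree with its other coefficients in $\mathfrak m_R$. In that case the pair $(R\{y\},(G))$ is henselian, with completion $R[[y]]$ (see [GO, §4]). By Weierstrass preparation, a nonzero nonunit power series over a field becomes, after a change of coordinates, a unit times a distinguished polynomial in the last variable.

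**Theorem 2.3.1** (Elkik [El, Théorèmes 5, 7 and 2 bis, Lemme 1]). *Let $(R,(\delta))$ be a noetherian henselian pair. Denote $\delta$-adic completion by a hat.*

1. *Every finite $\widehat R$-algebra étale outside $V(\delta)$ is obtained by base change from a finite $R$-algebra.*
2. *Let $B$ be an $\widehat R$-algebra of finite type, smooth outside $V(\delta)$. There is an $R$-algebra $B_0$ of finite type, smooth outside $V(\delta)$, with $\widehat{B_0}\simeq\widehat B$ over $\widehat R$.*

*Now let $B=R[X_1,\dots,X_s]/(f)$ be smooth outside $V(\delta)$.*

3. *For every $N$, each zero of $f$ in $\widehat R^s$ is congruent modulo $\delta^N$ to a zero in $R^s$.*
4. *Suppose that $R=\widehat R$ and that $\delta$ is not a zero divisor. There is an integer $h$ with the following property. If $N>2h$, if $\mathfrak a$ is an ideal, and if $\xi\in R^s$ satisfies $f(\xi)\equiv0 \bmod \delta^N\mathfrak a$, then $f$ has a zero congruent to $\xi$ modulo $\delta^{N-h}\mathfrak a$.*

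For (4), see also [GR, 5.4.13].

### 2.4. Differentials

Let $A$ be as in 1.3, with maximal ideal $\mathfrak m$.

In characteristic zero, fix a coefficient field $\kappa$ and put $e=0$. Let $\Omega$ be the finite module of continuous differentials of $A$ over $\kappa$, and let $\beta$ denote the empty family.

In characteristic $p$, write $[k:k^p]=p^e$ and put $\Omega=\Omega^1_{A/\mathbf Z}$. This module is finite because $A$ is finite over $A^p$. By Cohen's theorem, any family $\beta=(\beta_1,\dots,\beta_e)$ lifting a $p$-basis of $k$ lies in a unique coefficient field $\kappa$.

For a prime $\mathfrak q$, put $\Omega(\mathfrak q)=\Omega\otimes_A\operatorname{Frac}(A/\mathfrak q)$. The ring $A/\mathfrak q$ is finite over a power series ring over $\kappa$, and the $p$-rank is invariant under finite field extensions. Hence
$$\dim\ \Omega(\mathfrak q)/\langle d\mathfrak q\rangle=e+\dim A/\mathfrak q .$$
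In particular $\Omega$ has rank $e+n$. If $\mathfrak q$ has height one, then $\mathfrak qA_{\mathfrak q}$ is principal, so $\dim\Omega(\mathfrak q)=e+n$ as well.

**Proposition 2.4.1.** *Under the hypotheses of 1.3, one can choose $\beta$ and a system of parameters $t_1,\dots,t_{n-1},y$ with the following properties. Here $R=\kappa[[t_1,\dots,t_{n-1}]]$ and $M=\Omega/\langle d\beta,dt\rangle$.*

1. *There is a distinguished polynomial $G\in R[y]$, lying in every $\mathfrak p_j$, such that the finite morphism $R[[y]]\to A$ is étale outside $V(G)$.*
2. *The fibre of $M$ at each prime of height at most one has dimension $1$.*
3. *For every $j$, the fibre of $M$ at $\mathfrak p_j$ is spanned by $d\mathfrak p_j$.*

The proof is in §7.

## 3. Lower bound for $u_d(K)$

**Lemma 3.1.** *If $L$ is a discretely valued field with residue field $\ell$, then $u_d(L)\geq d\cdot u_d(\ell)$.*

*Proof.* Lift an anisotropic diagonal form over $\ell$ to a diagonal form $f$ over the valuation ring. The value of $f$ at a nonzero vector is nonzero, with valuation divisible by $d$. Let $\pi$ be a uniformizer. The nonzero terms of $\sum_{l=0}^{d-1}\pi^lf(X^{(l)})$ then have distinct valuations, so this form is anisotropic. ∎

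**Proposition 3.2.** *Let $A$ be an excellent henselian local domain of dimension $n$, with residue field $k$ and fraction field $K$. Then $u_d(K)\geq d^n u_d(k')$ for some finite extension $k'/k$.*

*Proof.* The normalization of $A$ is finite, local, henselian and excellent, so we may assume that $A$ is normal. If $n>0$, choose a prime $\mathfrak p$ of height one. Apply 3.1 to $A_{\mathfrak p}$ and the induction hypothesis to $A/\mathfrak p$, which has dimension $n-1$. ∎

If $k$ is finitely generated of transcendence degree $i$ over an algebraically closed field, then $i$ applications of 3.1 give $u_d(k')\geq d^i$. This is the lower bound in 1.2.

## 4. Algebraization in relative dimension two

In this section we prove 1.3. We may assume $r\geq1$. Put
$$\mathfrak d=\mathfrak p_1\cap\dots\cap\mathfrak p_r,\qquad D=A/\mathfrak d,$$
and choose $R$, $y$, $G$, $M$ as in 2.4.1.

### 4.1. The relative curve

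By 2.3.1(1), applied to $(R\{y\},(G))$, the ring $A$ is the base change of a finite $R\{y\}$-algebra. There are therefore an $R$-algebra $B$ of finite type and a closed point $b$ of $\operatorname{Spec}B$ such that $A$ is the completion of $B_b$. After shrinking around $b$, we may assume that $B$ is a domain. It has transcendence degree one over $R$.

**Lemma 4.1.1.** *The ring $D$ is finite over $R$. After further shrinking of $B$, there is a nonzero $\delta\in\mathfrak m_R$ such that, outside $V(\delta)$, the $R$-algebra $B$ is smooth and the $R$-algebra $D$ is étale.*

*Proof.* The modules $\Omega^1_{B/R}\otimes_BA$ and $M$ both represent the $R$-derivations of $A$ into finite $A$-modules, so they are isomorphic. Let $Z\subset\operatorname{Spec}B$ be the closed set where the fibre of $\Omega^1_{B/R}$ has dimension at least two.

By faithful flatness, every prime of $B_b$ lies under a prime of $A$ of the same height. It follows from 2.4.1(2) that the components of $Z$ through $b$ have codimension at least two. Shrink $B$ to remove the other components. Then $Z$ misses the generic fibre of $B$ over $R$, since that fibre is a curve. The generic fibre is therefore smooth.

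Since $G\in\mathfrak d$, the ring $D$ is finite over $R$. Each $A/\mathfrak p_j$ has dimension $n-1$, hence contains $R$. By 2.4.1(3), its fraction field is separable over $\operatorname{Frac}R$. Thus the generic fibre of $D$ is étale.

Both properties spread out over $R[1/\delta]$ for some nonzero $\delta$, which we may take in $\mathfrak m_R$. ∎

### 4.2. Algebraization over the base

Change coordinates in $R$, and multiply $\delta$ by a unit, so that
$$R=S[[x]],\qquad S=\kappa[[t_1,\dots,t_{n-2}]],$$
with $\delta\in S[x]$ distinguished. Put $R_0=S\{x\}$. The pair $(R_0,(\delta))$ is henselian, with completion $R$.

By 2.3.1(2), there is an algebra
$$B_0=R_0[X_1,\dots,X_s]/(f),$$
smooth outside $V(\delta)$, with the same $\delta$-adic completion as $B$. We obtain an $R_0$-homomorphism $\iota:B_0\to A$. Put $\mathfrak n=\iota^{-1}(\mathfrak m)$. Since $\delta\in\mathfrak m$, the map $\iota$ induces an isomorphism $\widehat\iota$ from the $\mathfrak n$-adic completion of $B_0$ onto $A$.

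By 2.3.1(1), we also have $D=D_0\otimes_{R_0}R$ with $D_0$ finite over $R_0$. The pair $(D_0,(\delta))$ is henselian, with completion $D$, and $D_0\subset D$.

The image of $B_0$ in $D$ need not lie in $D_0$. The next lemma corrects this.

**Lemma 4.2.1.** *There is an $R_0$-homomorphism $\varphi:B_0\to A$, congruent to $\iota$ modulo $\delta^2$, whose reduction modulo $\mathfrak d$ takes values in $D_0$.*

*Proof.* Let $h$ be given by 2.3.1(4) for the pair $(A,(\delta))$ and the algebra $B_0\otimes_{R_0}A$. Put $N=2h+2$ and $\xi=\iota(X)\in A^s$.

By 2.3.1(3), the image of $\xi$ in $D^s$ is congruent modulo $\delta^N$ to a zero $\eta\in D_0^s$ of $f$. Lift $\eta$ to $\xi'\in A^s$ with $\xi'\equiv\xi \bmod\delta^N$. The entries of $f(\xi')$ lie in $\delta^NA\cap\mathfrak d$. This ideal equals $\delta^N\mathfrak d$, because $\delta$ belongs to none of the $\mathfrak p_j$.

By 2.3.1(4), $f$ has a zero $\xi''\equiv\xi'\bmod\delta^{N-h}\mathfrak d$. It reduces to $\eta$ modulo $\mathfrak d$ and is congruent to $\xi$ modulo $\delta^2$. Put $\varphi(X)=\xi''$. ∎

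### 4.3. End of the proof

We have $\varphi^{-1}(\mathfrak m)=\mathfrak n$. The endomorphism $\widehat\varphi\circ\widehat\iota^{\,-1}$ of $A$ induces the identity on $A/\mathfrak m^2$. It is therefore surjective, hence bijective since $A$ is noetherian. Thus $\widehat\varphi$ is an isomorphism.

Let $A_0$ be the henselization of $(B_0)_{\mathfrak n}$, embedded in $A$ by $\widehat\varphi$. It is an excellent normal domain with completion $A$. As $R_0$ is a filtered colimit of étale $S[x]$-algebras, $A_0$ is the henselization at a closed point of an $S$-algebra of finite type. It has dimension $n$ and the same residue field as $S$. The dimension formula shows that its transcendence degree over $S$ is $n-(n-2)=2$.

Put $\mathfrak q_j=\mathfrak p_j\cap A_0$. By 4.2.1, the ring $B_0/\varphi^{-1}(\mathfrak p_j)$ is finite over $R_0$, so it has dimension at most $n-1$. Since $(B_0)_{\mathfrak n}$ has dimension $n$, we have $\mathfrak q_j\neq0$. By 2.2.1, the completion $A/\mathfrak q_jA$ of $A_0/\mathfrak q_j$ is a domain. So $\mathfrak q_jA$ is a nonzero prime contained in the height one prime $\mathfrak p_j$, and the two are equal. This proves 1.3. ∎

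**Corollary 4.4.** *Let $A$ be as in 1.3, with fraction field $K$. Let $d$ be invertible in $A$, and let $a_1,\dots,a_m\in K^\times$. There is a subfield $F\subset K$, of transcendence degree two over a field isomorphic to $k((t_1,\dots,t_{n-2}))$, such that $a_l\in F^\times K^{\times d}$ for all $l$.*

*Proof.* After multiplying by $d$-th powers, we may assume that the $a_l$ lie in $A$. Apply 1.3 to the height one primes containing their product, and put $F=\operatorname{Frac}A_0$.

Let $a$ be one of the $a_l$, with divisor $\sum n_j\mathfrak p_j$. The ideal $I=\bigcap_j\mathfrak q_j^{(n_j)}$ of $A_0$ is reflexive, and so is $IA$ by flatness. Since $\mathfrak q_jA=\mathfrak p_j$, the ideals $IA$ and $aA$ have the same divisor. Hence they are equal.

It follows that $I\otimes_{A_0}k=IA\otimes_Ak$ has dimension one, so $I=a_0A_0$ for some $a_0$. Then $a/a_0$ is a unit of $A$, hence the product of an element of $\kappa^\times\subset F^\times$ and an element of $1+\mathfrak m$. The latter is a $d$-th power by Hensel's lemma. ∎

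## 5. Upper bound for $u_d(K)$

**Theorem 5.1.** *Let $A$ be an excellent henselian local domain of dimension $n\geq2$ containing a field, with residue field $k$ and fraction field $K$. Suppose that $k((t_1,\dots,t_{n-2}))$ is $C_j$. Then $u_d(K)\leq d^{\,j+2}$ for every $d$ invertible in $k$.*

*Proof.* Normalizing $A$ replaces $k$, and hence $k((t_1,\dots,t_{n-2}))$, by a finite extension. By 2.1.1 and 2.2.1 we may therefore assume that $A$ is normal and complete. Here we use that the completion of an excellent normal local ring is normal.

In characteristic $p$, an anisotropic form over $k$ remains anisotropic over $k((t_1,\dots,t_{n-2}))$, as one sees by taking leading terms. Thus $k$ is $C_j$, and $[k:k^p]$ is finite.

Let $\sum_{l=1}^ma_lX_l^d$ be a form with nonzero coefficients and $m>d^{j+2}$. By 4.4, after rescaling the variables, its coefficients lie in a subfield $F$ of transcendence degree two over a $C_j$ field. By 2.1.1 the field $F$ is $C_{j+2}$, so the form is isotropic. ∎

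*Proof of 1.2.* If $k$ is $C_i$, then $k((t))$ is $C_{i+1}$. Apply 5.1 with $n=3$ and $j=i+1$. The case of equality follows from §3. ∎

## 6. The case of a divisor with normal crossings outside a curve

Over a regular ring, more variables can be algebraized when the singularities of the divisor are milder.

Let $R=k[[x_1,\dots,x_n]]$, with $n\geq1$ and maximal ideal $\mathfrak m$, and let $P_1,\dots,P_r\in\mathfrak m$ be nonzero. Let $I$ be the ideal of $r\times r$ minors of the $r\times(n+r)$ matrix
$$\big(\ \partial P_j/\partial x_l\ \ \big|\ \ \operatorname{diag}(P_1,\dots,P_r)\ \big).$$
A point lies outside $V(I)$ exactly when those $P_j$ which vanish there have independent differentials there.

**Theorem 6.1.** *Suppose that $\dim V(I)\leq1$, that $k$ is $C_i$ and that $d$ is invertible in $k$. Consider a diagonal form of degree $d$ whose coefficients are units of $R$ times monomials in the $P_j$. If it has more than $d^{\,i+n}$ variables, it is isotropic over $\operatorname{Frac}R$.*

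*Proof.* We use Tougeron's implicit function theorem [To]. Let $E$ be a system of $r$ power series in $x$ and further variables $W$, and let $I$ be the ideal of $r\times r$ minors of $(\partial E/\partial W)(x,0)$. The theorem says that if $E(x,0)\equiv0\bmod I^2J$ for an ideal $J\subset\mathfrak m$, then $E$ has a zero $W\equiv0\bmod IJ$.

By prime avoidance, choose coordinates such that $R/I^2\mathfrak m^2$ is finite over $k[[x_1]]$; the ideal $I$ does not depend on the coordinates. There are then $Q_j\in k[[x_1]][x_2,\dots,x_n]$ with $Q_j\equiv P_j\bmod I^2\mathfrak m^2$. Apply Tougeron's theorem, with $J=\mathfrak m^2$, to the equations
$$(1+v_j)\,P_j(x+w)-Q_j(x)=0\qquad(1\leq j\leq r)$$
in the unknowns $W=(w,v)$. We obtain a solution with entries in $\mathfrak m^2$.

The automorphism $x\mapsto x+w$ of $R$ takes each $P_j$ to a unit times $Q_j$. Every unit of $R$ is a constant times a $d$-th power. After this automorphism and a rescaling of the variables, the form is therefore defined over $k((x_1))(x_2,\dots,x_n)$. This field is $C_{i+n}$ by 2.1.1. ∎

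## 7. Appendix: the choice of parameters

We prove 2.4.1, starting from the following theorem. In characteristic zero it is Cohen's structure theorem.

**Theorem 7.1** (Cohen–Gabber, [GO, 7.1]). *A complete noetherian local domain containing a field is finite and generically étale over a power series ring over one of its coefficient fields.*

We shall perturb the parameters and the lifts of the $p$-basis, as in Gabber's proof of 7.1. Put $\mathfrak d=\bigcap_j\mathfrak p_j$.

### 7.2. Stability of the first condition

For a choice of $(\beta,t,y)$, let $\Phi$ be the zeroth Fitting ideal of $\Omega/\langle d\beta,dt,dy\rangle$. Consider the condition
$$\mathfrak m^c\subset(t,y)\quad\text{and}\quad\mathfrak m^c\subset(t)+\Phi\mathfrak d. \tag{$\star$}$$

*It holds for some choice and some $c\geq1$.* Choose $\kappa[[t,y]]\subset A$ by 7.1, and let $\beta$ be a $p$-basis of $\kappa$ in characteristic $p$. Then $\Phi\mathfrak d\neq0$, so this ideal contains a nonzero nonunit of $\kappa[[t,y]]$. After a change of coordinates it contains a distinguished polynomial in $y$, which gives $(\star)$.

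*It is preserved when $\beta$ and $t$ are changed by elements of $\mathfrak m^{c+2}$.* Their differentials change by elements of $\mathfrak m^{c+1}\Omega$. So both ideals in $(\star)$ are unchanged modulo $\mathfrak m^{c+1}$, and Nakayama's lemma applies.

*It implies 2.4.1(1).* Under $(\star)$, the ring $A$ is finite over $R[[y]]$ and $A/\Phi\mathfrak d$ is finite over $R$. Thus $\Phi\mathfrak d$ contains a monic polynomial in $y$ over $R$, and hence a distinguished one, say $G$. Since $\Phi$ annihilates $\Omega^1_{A/R[[y]]}$, the morphism $R[[y]]\to A$ is unramified outside $V(G)$. A dominant unramified morphism from an integral scheme to a normal one is étale.

### 7.3. An avoidance lemma

Let $\Pi$ be a finite set of nonmaximal primes. There is an infinite set $\Lambda\subset A$ whose elements satisfy $d\lambda=0$ and are pairwise distinct modulo each prime of $\Pi$. In characteristic zero, take $\Lambda=\mathbf Z$. In characteristic $p$, choose $\mu\in\mathfrak m$ outside the primes of $\Pi$, and take $\Lambda=\{\mu^{pa}:a\geq1\}$.

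Let $\mathfrak q\in\Pi$, and let $H\subset\Omega(\mathfrak q)$ be a subspace which does not contain both $dv$ and $dw$. Then
$$d(v+\lambda w)=dv+\lambda\,dw\in H\quad\text{for at most one }\lambda\in\Lambda. \tag{$\star\star$}$$

**Lemma 7.3.1.** *Let $\mathfrak q_1,\dots,\mathfrak q_s$ be nonmaximal primes, not necessarily distinct, and let $H_a\subsetneq\Omega(\mathfrak q_a)$ be proper subspaces. Every class modulo $\mathfrak m^N$ contains an element $v$ such that $dv\notin H_a$ for all $a$.*

*Proof.* The set $d(\mathfrak m^N)$ spans each $\Omega(\mathfrak q_a)$. Indeed, for $\mu\in\mathfrak m\setminus\mathfrak q_a$ and $g\in A$ we have $\mu^Ndg=d(\mu^Ng)-g\,d(\mu^N)$.

Suppose that $v$ satisfies the conditions for $a<s$. Choose $w\in\mathfrak m^N$ with $dw\notin H_s$. By $(\star\star)$, the element $v+\lambda w$ satisfies all the conditions for all but finitely many $\lambda\in\Lambda$. ∎

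### 7.4. End of the proof

Write $(\beta,t)=(v_1,\dots,v_{e+n-1})$ and put $N=c+2$. Since $n\geq2$, primes of height at most one are not maximal. Consider the following vector spaces:

- $\Omega(\mathfrak q)$ for $\mathfrak q$ of height at most one, of dimension $e+n$;
- $\Omega_j=\Omega(\mathfrak p_j)/\langle d\mathfrak p_j\rangle$ for $1\leq j\leq r$, of dimension $e+n-1$.

Conditions (2) and (3) of 2.4.1 say that $dv_1,\dots,dv_{e+n-1}$ are linearly independent in all these spaces. By 7.2, it suffices to achieve this by changing the $v_l$ modulo $\mathfrak m^N$.

Suppose that it has been achieved for $v_1,\dots,v_{l-1}$, where $l\leq e+n-1$. By 7.3.1, we can change $v_l$ so that $dv_1,\dots,dv_l$ are independent in $\Omega(0)$ and in every $\Omega_j$. They are then dependent in $\Omega(\mathfrak q)$ for only a finite set $\Pi_0$ of height one primes.

Since $l<e+n$, Lemma 7.3.1 provides $w\in\mathfrak m^N$ such that $dw$ lies outside the span of $dv_1,\dots,dv_l$, both in $\Omega(0)$ and in $\Omega(\mathfrak q)$ for every $\mathfrak q\in\Pi_0$. Let $\Pi$ consist of the $\mathfrak p_j$ and of the finitely many height one primes at which $dv_1,\dots,dv_l,dw$ are dependent. Choose $\Lambda$ for $\Pi$ as in 7.3, and consider the family
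$$dv_1,\ \dots,\ dv_{l-1},\ d(v_l+\lambda w),\qquad\lambda\in\Lambda.$$

At a prime of height at most one outside $\Pi$, this family is independent for every $\lambda$. In $\Omega(\mathfrak q)$ for $\mathfrak q\in\Pi$, and in each $\Omega_j$, at least one of $dv_l$ and $dw$ lies outside the span of $dv_1,\dots,dv_{l-1}$. By $(\star\star)$, each of these finitely many spaces excludes at most one value of $\lambda$. Replacing $v_l$ by $v_l+\lambda w$ for any remaining value completes the induction, and the proof of 2.4.1. ∎
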